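\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Hom}{Hom}

\title[Lipschitz Functions on the Square Lattice]{Uniform Lipschitz Functions on the Square Lattice are Delocalized}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

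\begin{abstract}
We study a uniformly random integer-valued function on the square lattice whose values at adjacent vertices differ by at most one. The same model is known to delocalize on the triangular and hexagonal lattices. Those proofs compare two percolation processes which cannot cross each other, and on the square lattice the corresponding processes do cross.

We prove that the model delocalizes on the square lattice. The variance grows at least logarithmically, which is the predicted order, both on the torus and in a box with zero boundary values. The same follows for random graph homomorphisms from the non-planar graph $\Z^2\times\{0,1\}$ to $\Z$. The main step removes the crossings one diagonal at a time, replacing a steep face by a flat one and using the entropy of a vertex freed by this operation.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{Lipschitz function} on a graph $G$ is a map $h\colon V(G)\to\Z$ with $|h(x)-h(y)|\le 1$ for all adjacent $x,y$. If the difference is always exactly one, $h$ is called a \emph{homomorphism}. For a finite connected graph $G$ and a vertex $v_0$, write $\Lip(G,v_0)$ and $\Hom(G,v_0)$ for the Lipschitz functions and the homomorphisms vanishing at $v_0$. A uniformly chosen element of $\Lip(G,v_0)$ is a basic model of a random surface, known in physics as the restricted solid-on-solid model at infinite temperature. It is \emph{localized} if its variance stays bounded as the graph grows, and \emph{delocalized} otherwise.

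Peled \cite{Peled} proved localization on $\Z^d$ for large $d$ and asked about two dimensions. There, real-valued Lipschitz functions delocalize \cite{MP}, but an integer-valued surface may do either. Fr\"ohlich and Spencer \cite{FS} proved delocalization of the discrete Gaussian and solid-on-solid models at high temperature; see \cite{AHPS,LO,DEG} for other potentials with special structure. Homomorphisms on $\Z^2$ were treated in \cite{CPST,DHLRR}.

For uniform Lipschitz functions, the known results depend on the lattice. On the triangular lattice, Glazman and Manolescu \cite{GM} proved that the variance is logarithmic. Weighted versions are covered by \cite{DGPS,GL}, and a recent preprint \cite{OAI} gives the scaling limit. Lammers \cite{Lammers}, building on Sheffield \cite{Sheffield}, proved delocalization on periodic planar graphs of maximum degree three, and Karrila \cite{Karrila} obtained logarithmic variance on the hexagonal lattice. To our knowledge, the following has remained open.

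\medskip
\noindent{\bf Question.} Is the uniform Lipschitz function on $\Z^2$ delocalized?
\medskip

We show that it is, with a logarithmic lower bound on the variance. We do not address the matching upper bound.

Our argument resembles the work of Peled and Spinka \cite{PS} on one-dimensional homomorphisms with long-range constraints. They describe a height function by a coarse structure, free signs attached to its pieces, and free local fluctuations. They then control a rigid, steep pattern by replacing it with a flat one and counting the fluctuations which this releases. We make a similar replacement for the pattern which obstructs the planar arguments on $\Z^2$.

Here is an outline. Suppose that the surface is flat at height $0$. Inside a circuit along which $h\ge0$ on both sides, a reflection about $1/2$ raises the surface at no cost. Such circuits must therefore be absent, and so the edges touching $\{h<0\}$ percolate. By symmetry, so do the edges touching $\{h>0\}$. On a graph of degree three the two processes cannot cross, which is the contradiction found in \cite{Lammers}. On $\Z^2$ they cross at the pattern
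\begin{equation}\label{eq:saddle}
\begin{matrix} 0&\mathbf{1}&\mathbf{0}\\ -1&\mathbf{0}&\mathbf{-1}\\ 0&1&0\end{matrix}
\end{equation}
and at its rotation by a right angle.

We sweep a diagonal line across the lattice. Ahead of the line, a path may use the edges touching positive vertices. Behind it, a path may go wherever it does not cross the negative process. When the line passes the center of \eqref{eq:saddle}, a connection is lost. When it passes the same pattern with the bold face replaced by zeros, that connection is gained. This replacement is not always possible, since the $1$ may be held up by a $2$ above it. Changing the sign of a piece of the surface repairs this at the price of injectivity, and we make up the deficit by freeing the upper right vertex. Thus the probability of a crossing does not decrease during the sweep. An entropy argument turns the resulting inequality into the variance bound.

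\section{Main Results}

\subsection{Delocalization}
Let $T_L:=(\Z/L\Z)^2$ be the discrete torus, and let $\|x\|$ denote the $\ell^\infty$ distance from $x$ to $0$. Let $\Lambda_L:=\{-L,\dots,L\}^2$ and $\partial\Lambda_L:=\Lambda_L\setminus\Lambda_{L-1}$.

\begin{thm}\label{thm:torus}
There are absolute constants $C,c>0$ such that for every $L$, a uniformly chosen $h\in\Lip(T_L,0)$ satisfies
\[ \Var(h(x))\ge c\log\|x\|-C,\qquad x\in T_L\setminus\{0\}. \]
\end{thm}

\begin{thm}\label{thm:box}
There are absolute constants $C,c>0$ such that if $h$ is uniform among the Lipschitz functions on $\Lambda_L$ which vanish on $\partial\Lambda_L$, then
\[ \Var(h(0))\ge c\log L-C. \]
\end{thm}

Homomorphisms on the Cartesian product $T_L\times\{0,1\}^d$ are delocalized for $d=0$ \cite{CPST,DHLRR} and localized for large $d$ \cite{Peled}. Theorem~\ref{thm:torus} decides the first non-planar case.

\begin{cor}\label{cor:hom}
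There are absolute constants $C,c>0$ such that for even $L$, a uniformly chosen $f\in\Hom(T_L\times\{0,1\},(0,0))$ satisfies $\Var(f(x,0))\ge c\log\|x\|-C$ for all $x\ne0$.
\end{cor}

\subsection{The crossing inequality}
The results above rest on an exact inequality. For $x=(x_1,x_2)\in\Z^2$ set
\[ \ell(x):=x_2-x_1,\qquad p(x):=x_1+x_2. \]
Given an integer $s$, let $\cH^+$ be the event that some path in the strip $\{|p|\le s\}$ joins $\{\ell=2s\}$ to $\{\ell=-2s\}$ using only edges which have an endpoint with $h\equiv1\pmod 4$. Define $\cH^-$ in the same way, with $\ell$ and $p$ exchanged and with $h\equiv-1\pmod4$. Both events depend only on the values of $h$ in $\Lambda_{2s}$.

\begin{thm}\label{thm:crossing}
Let $s\ge10$ and let $U\subset\Z^2$ be a connected set whose complement is finite and contains $\Lambda_{2s}$. If $h$ is uniform among the Lipschitz functions on $\Z^2$ which vanish on $U$, then
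\[ \Pr(\cH^+)+\Pr(\cH^-)\le1. \]
\end{thm}

The two events are not disjoint, because of \eqref{eq:saddle}.

\medskip
\noindent{\bf Conventions.} The letters $C,c$ stand for positive absolute constants, which need not be the same at each appearance. Logarithms are natural. A \emph{$*$-path} is a path which may also step along diagonals of faces.

\section{Preliminaries}

This section lists the known results which we use. None is needed for Theorem~\ref{thm:crossing}.

The maximum and the minimum of two Lipschitz functions are Lipschitz. The FKG and Holley inequalities (see \cite[Chapter~2]{Grimmett}) therefore give two standard facts. First, a uniform Lipschitz function with prescribed boundary values is stochastically increasing in these values. Second, a measure on Lipschitz functions whose weight is a product of single-vertex weights is positively associated.

We also use a correlation inequality of Benjamini, H\"aggstr\"om and Mossel.

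\begin{thm}[{\cite[Proposition~2.3]{BHM}}]\label{thm:BHM}
Let $G$ be finite, connected and bipartite, and let $f$ be uniform in $\Hom(G,v_0)$. Then any two increasing functions of $|f|$ are non-negatively correlated.
\end{thm}

The two models are linked by a bijection due to Yadin (see \cite{Peled}). Let $G$ be bipartite, and call one of the two vertex classes of $G\times\{0,1\}$ even. Then
\begin{equation}\label{eq:yadin}
u(x):=\max\{f(x,0),f(x,1)\}
\end{equation}
maps the homomorphisms $f$ on $G\times\{0,1\}$ which are even on the even class bijectively to the Lipschitz functions $u$ on $G$. The inverse sets $f(x,i)$ to be the element of $\{u(x)-1,u(x)\}$ of the correct parity.

Next is the Russo--Seymour--Welsh theorem of K\"ohler-Schindler and Tassion.

\begin{thm}[{\cite[Theorem~1]{KST}}]\label{thm:RSW}
For every $\rho\ge1$ there is an increasing homeomorphism $\Psi_\rho$ of $[0,1]$ with the following property. Consider a positively associated bond percolation on $\Z^2$ which is invariant under the symmetries of $\Z^2$, and let $q(m,n)$ be the probability of an open left-right crossing of $[-m,m]\times[-n,n]$. Then $q(\rho n,n)\ge\Psi_\rho(q(n,\rho n))$ for all $n\ge1$.
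\end{thm}

The last tool is a discrete Brunn--Minkowski inequality, which originates with Klartag and Lehec \cite{KL}. We state it for indicator functions. Rounding is coordinatewise.

\begin{thm}[{\cite[Theorem~1.2]{HKS}}]\label{thm:BM}
Let $X,Y,W\subset\Z^N$ be finite. If $\lfloor\frac{x+y}2\rfloor$ and $\lceil\frac{x+y}2\rceil$ belong to $W$ for all $x\in X$ and $y\in Y$, then $|X||Y|\le|W|^2$.
\end{thm}

Let $Q_r:=\{0,\dots,r\}^2$, and let $Z_r^\tau$ be the number of Lipschitz functions on $Q_r$ with boundary values $\tau$.

\begin{lemma}\label{lem:center}
Let $X$ be a set of Lipschitz functions on $Q_r$ with common boundary values, contained in a Euclidean ball of radius $\rho$. Then $|X|$ is at most the number of Lipschitz functions $h$ on $Q_r$ with zero boundary values and $\|h\|_2\le\rho+r/2$. In particular, $Z^\tau_r\le Z_r^0$ for all $\tau$.
\end{lemma}
\begin{proof}
For $h,h'\in X$, both roundings of $(h-h')/2$ are Lipschitz, vanish on the boundary and have norm at most $\rho+r/2$. Apply Theorem~\ref{thm:BM} with $Y=-X$.
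\end{proof}

\section{The Crossing Inequality}\label{sec:crossing}

In this section we prove Theorem~\ref{thm:crossing}. We interpolate between two percolation processes and compare pivotal configurations by local changes, in the spirit of Aizenman and Grimmett \cite{AG}. There is no small parameter here, so each comparison has to hold with constant one.

\subsection{Definitions}
Fix $s$ and $U$ as in the theorem. Let $\cF$ be the set of Lipschitz functions on $\Z^2$ which equal an even constant on $U$. The coarse structure of $h\in\cF$ is the folded function
\[ \psi:=\sin(\pi h/2), \]
which is a Lipschitz function with values in $\{-1,0,1\}$. (Heights modulo $4$ are also used in \cite{GM,GL}.) In this section a vertex is called \emph{positive}, \emph{zero} or \emph{negative} according to the sign of $\psi$. Note that $\psi=h$ at the neighbors of any vertex where $h$ vanishes.

If $h(x)=2$, \emph{flipping at $x$} means replacing $h$ by $2-h$ on the connected component of $x$ in $\{h\ge2\}$. If $h(x)=-2$, it means replacing $h$ by $-2-h$ on the component of $x$ in $\{h\le-2\}$. Flips play the role of the signs of the chains in \cite{PS}.

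\begin{claim}\label{cl:flip}
\leavevmode
\begin{enumerate}[(i)]
\item Flipping at $x$ preserves $\psi$. It maps each of the sets $\{h\in\cF: h(x)=2\}$ and $\{h\in\cF: h(x)=-2\}$ injectively into $\{h\in\cF:h(x)=0\}$.
\item If $\psi(v)=0$, then among the $h\in\cF$ which fold to $\psi$, as many vanish at $v$ as vanish on $U$.
\end{enumerate}
\end{claim}
\begin{proof}
Suppose that $h(x)=2$, and let $K$ be the flipped component. Every vertex outside $K$ and adjacent to it has height $1$. Hence the new function is Lipschitz, and $K$ is recovered from it as the component of $x$ in $\{h\le0\}$. As $U$ is connected, it lies inside $K$ or outside it, so the new function is in $\cF$. The case $h(x)=-2$ is symmetric.

For (ii), the maps $z\mapsto z+4j$ and $z\mapsto 2-z+4j$, $j\in\Z$, form a group which preserves $\sin(\pi z/2)$ and acts simply transitively on the even integers. Each orbit of functions folding to $\psi$ thus contains exactly one function of each kind.
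\end{proof}

We call $\{\ell=k\}$ \emph{line $k$}, and the words above and below refer to the value of $\ell$. Each edge has an upper and a lower endpoint, lying on consecutive lines. A vertex is \emph{blocked} if it is negative or if two opposite neighbors of it are negative. We consider two rules for opening an edge.
\begin{itemize}
\item \emph{Old rule:} the edge is open if it has a positive endpoint.
\item \emph{New rule:} the edge is open if its upper endpoint is not negative and its lower endpoint is not blocked.
\end{itemize}
Let $\omega_k$ be the configuration in which the edges whose lower endpoint is on or above line $k$ follow the new rule, and all others follow the old rule. A \emph{crossing} is an open path in $\{|p|\le s\}$ from line $2s$ to line $-2s$.

\begin{prop}\label{prop:step}
For $-2s+2\le k\le 2s-1$,
\[ \Pr(\omega_{k+1}\text{ has a crossing})\le\Pr(\omega_k\text{ has a crossing}). \]
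\end{prop}

A \emph{dead end} is a vertex off the lines $\pm2s$ with exactly one open edge. Closing that edge does not affect the existence of a crossing.

\subsection{The gates}
Fix $k$ as in the proposition. The configurations $\omega_{k+1}$ and $\omega_k$ differ only on the edges between lines $k+1$ and $k$, which we call \emph{middle edges}. Enumerate line $k$ as $V_i:=V_0+(i,i)$, and put
\begin{gather*}
N_i:=V_i+(0,1),\qquad A_i:=V_i+(-1,1),\qquad D_i:=V_i+(-1,2),\\
E_i:=V_i+(1,0),\qquad B_i:=V_i+(1,-1).
\end{gather*}
Thus $N_i,A_i,D_i$ lie on lines $k+1,k+2,k+3$, and $E_i,B_i$ lie on lines $k-1,k-2$. In the lattice they are arranged as follows:
\[
\begin{matrix}
 &D_1&A_2&N_2& \\
D_0&A_1&N_1&V_2&E_2\\
A_0&N_0&V_1&E_1&B_2\\
N_{-1}&V_0&E_0&B_1& \\
V_{-1}&E_{-1}&B_0& &
\end{matrix}
\]
Let $F_i$ be the face with corners $V_i,N_i,V_{i+1},E_i$. Its middle edges are $N_iV_i$ and $N_iV_{i+1}$.

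The \emph{frame} of $h$ consists of the set of negative vertices above line $k$ and the set of positive vertices below line $k$. The following notions depend only on the frame.
\begin{itemize}
\item $F_i$ is an \emph{anchor} if $N_i$ is negative and $E_i$ is positive. In this case $V_i$ and $V_{i+1}$ are zero.
\item $N_i$ is \emph{flexible} if none of $N_i,A_i,A_{i+1}$ is negative, and $E_i$ is \emph{flexible} if none of $E_i,B_i,B_{i+1}$ is positive. A positive $N_i$ and a negative $E_i$ are always flexible.
\item $N_iV_i$ is \emph{critical} if $F_{i-1}$ is an anchor, and $N_iV_{i+1}$ is \emph{critical} if $F_{i+1}$ is an anchor.
\item A critical edge of $F_i$ is a \emph{gate} if both $N_i$ and $E_i$ are flexible. In this case $F_i$ is a \emph{gate face}.
\end{itemize}

A critical edge of $F_i$ is open under the old rule if and only if $N_i$ is positive. It is open under the new rule if and only if neither $N_i$ nor $E_i$ is negative. In particular, the state of a gate of $F_i$ under the old and new rules is, respectively,
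\begin{equation}\label{eq:states}
\alpha_i:=\mathbf 1_{\{\psi(N_i)=1\}}\qquad\text{and}\qquad\beta_i:=\mathbf 1_{\{\psi(E_i)=0\}}.
\end{equation}

Given states for the gates, define the \emph{intermediate configuration} as follows. Off the middle edges it agrees with $\omega_k$. A middle edge which is not critical is open if neither endpoint is negative. A critical edge of $F_i$ which is not a gate is open if $N_i$ is flexible.

\begin{claim}\label{cl:ends}
If $\omega_{k+1}$ has a crossing, then so does the intermediate configuration with gate states $\alpha$. If the intermediate configuration with gate states $\beta$ has a crossing, then so does $\omega_k$.
\end{claim}
\begin{proof}
With states $\alpha$, the intermediate configuration contains $\omega_{k+1}$. This gives the first statement.

Now take states $\beta$. If a critical edge of $F_i$ is open, then neither $N_i$ nor $E_i$ is negative, so the edge is open in $\omega_k$. Suppose that a non-critical middle edge, say $N_0V_0$, is open in the intermediate configuration and closed in $\omega_k$. Then $V_0$ is blocked although $V_0$ and $N_0$ are not negative. Hence $N_{-1}$ and $E_0$ are negative and $V_0$ is zero. Since $F_{-1}$ is not an anchor, $E_{-1}$ is not positive. Thus $V_0$ is a dead end, and the edge is not needed for a crossing. Edges of the form $N_iV_{i+1}$ are symmetric.
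\end{proof}

The next claim identifies the fluctuations which do not affect crossings.

\begin{claim}\label{cl:moves}
Each of the following changes of $\psi$ preserves the frame. For any fixed states of the gates, it also leaves unchanged whether the intermediate configuration has a crossing.
\begin{enumerate}[(i)]
\item Exchanging $0$ and $1$ at a vertex above line $k$, or $0$ and $-1$ at a vertex below line $k$.
\item Changing $V_1$ from $0$ to $-1$, provided that $E_0,E_1$ are not positive, and each of $N_0,N_1$ is negative or is a zero with no negative neighbor.
\item Changing $V_1$ from $0$ to $1$, provided that $N_0,N_1$ are not negative, and each of $E_0,E_1$ is positive or is a zero with no positive neighbor.
\end{enumerate}
\end{claim}
\begin{proof}
The frame is clearly preserved. The edges above the middle edges depend only on the set of negative vertices on or above line $k$. The edges below them depend only on the set of positive vertices on or below line $k$. So all edges other than the gates are determined by the frame and by the values on line $k$. This proves (i).

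In (ii) and (iii), neither $F_0$ nor $F_1$ is an anchor, so the middle edges at $V_1$ are not critical.

In (ii), neither $N_0$ nor $N_1$ becomes newly blocked, and the edges $V_1E_0,V_1E_1$ are closed before and after the change. The only effect is to close the middle edges at $V_1$. A self-avoiding crossing through $V_1$ must use both of them, so that $N_0$ and $N_1$ are zeros with no negative neighbor. Then $N_0A_1$ and $A_1N_1$ are open, before and after the change. As $p(A_1)=p(V_1)$, the crossing may pass through $A_1$ instead.

In (iii), the only effect is to open $V_1E_i$ for those $i\in\{0,1\}$ for which $E_i$ is zero. Such an $E_i$ had no open edge, so it becomes a dead end.
\end{proof}

\subsection{Main lemmas}\label{sec:main-lemmas}
Fix a frame. A \emph{run} is a maximal sequence of consecutive gate faces. A gate face is next to an anchor and is not itself an anchor. Hence there are finitely many runs, and each consists either of one face or of two faces lying between two anchors.

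We shall switch the runs from the old rule to the new rule one at a time. Fix a run, and fix one of the two rules for each of the other runs. For $h$ with the given frame, let $\phi_h$ be the indicator of a crossing in the intermediate configuration, regarded as a function of the states assigned to the faces of our run. (If a face has two gates, both receive its state.) This is an increasing Boolean function of one or two variables.

Fix a non-constant such function $\phi$. Among the $h$ which vanish on $U$, have the given frame and satisfy $\phi_h=\phi$, define the \emph{losses} and the \emph{gains} by
\[ \cL:=\{\phi(\alpha)=1,\ \phi(\beta)=0\},\qquad \cG:=\{\phi(\alpha)=0,\ \phi(\beta)=1\}. \]
Our aim is to show that $|\cL|\le|\cG|$.

The definitions are symmetric under reversing the direction of line $k$. We may therefore assume that $\phi$ depends on the state of $F_0$ and that $F_{-1}$ is an anchor. If $F_1$ is a gate face, it belongs to our run. The vertex $V_0$ is zero, and losses and gains are defined through $\psi$. So by Claim~\ref{cl:flip}(ii) we may instead count functions $h\in\cF$ with
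\[ h(V_0)=0,\qquad\text{and hence}\qquad h(N_{-1})=-1,\quad h(E_{-1})=1. \]

Apart from flips, we shall only change values at single vertices within $\ell^\infty$ distance $2$ of $V_0$. These lie outside $U$, because a non-constant $\phi$ requires a gate of $F_0$ in $\{|p|\le s,\ |\ell|\le2s\}$, and $s\ge10$. Each change will be of a kind listed in Claim~\ref{cl:moves}, and none will involve $N_i$ or $E_i$ with $i\notin\{0,1\}$. Thus all our operations preserve the frame and $\phi_h$.

\begin{lemma}\label{lem:one}
If $\phi$ depends only on the state of $F_0$, then $|\cL|\le|\cG|$.
\end{lemma}
\begin{proof}
By \eqref{eq:states}, the losses have $h(N_0)=1$ and $h(E_0)=-1$, and the gains have $h(N_0)=h(E_0)=0$. A loss contains the pattern \eqref{eq:saddle} around $V_0$, so that
\[ h(V_1)=h(A_0)=h(B_0)=0,\qquad h(A_1)\in\{0,1,2\},\qquad h(B_1)\in\{0,-1,-2\}. \]
Assign to each loss an upper type and a lower type by the following table.
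\[
\begin{array}{c|l|l}
\text{type}&\text{upper}&\text{lower}\\ \hline
2&h(A_1)=2\ \text{(so $h(N_1)=1$)}&h(B_1)=-2\ \text{(so $h(E_1)=-1$)}\\
1&h(N_1)=1,\ h(A_1)\ne2&h(E_1)=-1,\ h(B_1)\ne-2\\
0&h(N_1)=0,\ \text{no negative neighbor}&h(E_1)=0,\ \text{no positive neighbor}\\
{*}&h(N_1)=0,\ \text{some negative neighbor}&h(E_1)=0,\ \text{some positive neighbor}\\
-1&h(N_1)=-1&h(E_1)=1
\end{array}
\]
Let $z(i,j)$ be the number of losses of upper type $i$ and lower type $j$.

\smallskip
\noindent\emph{Step 1: producing gains.} If neither type is $2$, we may flatten $F_0$ by setting $h(N_0)=h(E_0)=0$. This gives a gain with $h(V_1)=0$, in which $N_0$ has no negative neighbor and $E_0$ has no positive neighbor.

Flattening may free the vertex $V_1$. If $i\in\{0,-1\}$ and $j\ne-1$, then by Claim~\ref{cl:moves}(ii), setting $h(V_1)=-1$ gives another gain. If $j\in\{0,-1\}$ and $i\ne-1$, then by Claim~\ref{cl:moves}(iii), so does setting $h(V_1)=1$. All these gains are distinct. Therefore, with $I:=\{1,0,*\}$,
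\begin{equation}\label{eq:gains}
|\cG|\ge\sum_{i,j\ne2}z(i,j)+\sum_{j\in I}z(0,j)+z(-1,1)+\sum_{i\in I}z(i,0)+z(1,-1).
\end{equation}

\smallskip
\noindent\emph{Step 2: bounding type $2$.} We claim that
\begin{equation}\label{eq:heavy}
z(1,j)\ge z(2,j)\quad\text{for all }j,\qquad\quad z(0,j)\ge\tfrac54\,z(2,j)\quad\text{for }j\ne-1.
\end{equation}
A flip at a vertex of height $2$ does not move any vertex of height at most $1$. So it maps losses to losses, preserves the lower type, and preserves upper type $0$. Flipping at $A_1$ gives the first inequality.

For the second, let $z'$ count the losses of type $(0,j)$ with $h(D_0)=1$. We first show that $z'\ge z(2,j)$. Take a loss of type $(2,j)$. Since $D_0$ is adjacent to both $A_0$ and $A_1$, we have $h(D_0)=1$. Since $h(N_1)=1$ and $h(E_1)\le0$, we have $h(V_2)\in\{0,1\}$. Flip at $A_1$, so that now $h(A_1)=0$ and $h(A_2)\in\{0,1,2\}$.
\begin{itemize}
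\item If $h(A_2)\le1$, set $h(N_1)=0$.
\item If $h(A_2)=2$, then $h(D_1)=1$, so all four neighbors of $A_1$ have height $1$. Flip at $A_2$, set $h(A_1)=1$, and set $h(N_1)=0$.
\end{itemize}
In both cases the neighbors of $N_1$ have heights in $\{0,1\}$ when $N_1$ is lowered. The result is thus a loss counted by $z'$. Its value at $A_1$ tells which case occurred, so the map is injective by Claim~\ref{cl:flip}(i).

Next, take a loss counted by $z'$. The lower neighbors $A_0,A_1$ of $D_0$ have heights in $\{0,1\}$. Consider the two upper neighbors of $D_0$ in turn, flipping at each if its height is $2$, and then set $h(D_0)=0$. This map is at most four-to-one, and its values are losses of type $(0,j)$ with $h(D_0)=0$. Hence $z(0,j)\ge z'+z'/4$, which proves \eqref{eq:heavy}.

We used only flips and Claim~\ref{cl:moves}(i). Both are symmetric under reflecting in line $k$ and negating $h$. So \eqref{eq:heavy} also holds with the two arguments of $z$ exchanged.

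\smallskip
\noindent\emph{Step 3: the count.} By Step 2, both $z(2,1)$ and $z(2,0)$ are at least $z(2,2)$. Consequently,
\[ \sum_{j\in I}z(0,j)+z(1,-1)\ge\frac54\sum_{j\in I}z(2,j)+z(2,-1)\ge\sum_{j\ne2}z(2,j)+\frac12z(2,2). \]
Symmetrically,
\[ \sum_{i\in I}z(i,0)+z(-1,1)\ge\sum_{i\ne2}z(i,2)+\frac12z(2,2). \]
Substituting both bounds in \eqref{eq:gains} gives $|\cG|\ge\sum_{i,j}z(i,j)=|\cL|$.
\end{proof}

The only increasing Boolean functions which depend on each of two variables are the minimum and the maximum.

\begin{lemma}\label{lem:two}
If the run is $F_0,F_1$ and $\phi$ is the minimum or the maximum, then $|\cL|\le|\cG|$.
\end{lemma}
\begin{proof}
Here $F_{-1}$ and $F_2$ are anchors, and $N_0,N_1,E_0,E_1$ are flexible. Suppose that $\phi$ is the minimum. In a loss, $N_0$ and $N_1$ are positive and at least one of $E_0,E_1$ is negative, so $V_1$ is zero. In a gain, $E_0$ and $E_1$ are zero and $N_0,N_1$ are not both positive.

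Consider a loss. We have $h(N_0)=1$ and $h(E_0)\in\{0,-1\}$, and $h(V_1)$ is even, so $h(V_1)=0$. Repeating this on $F_1$ gives $h(V_2)=0$. Each of $A_0,A_2$ has neighbors of heights $1$ and $-1$. Each of $B_0,B_2$ has a neighbor of height $1$ and a neighbor of height at most $0$, and is not positive. Hence $h$ vanishes at these four vertices.

Fix the values of this loss outside $\{N_0,N_1,E_0,E_1,V_1,A_1,B_1\}$. We count the losses and the gains which agree with them. Let $a$ be the number of values in $\{0,1\}$ at $A_1$ which are compatible with its upper neighbors $D_0,D_1$. These neighbors have height at most $1$, so the value $2$ is compatible only if both have height $1$, in which case $a=2$. Thus at most $3a/2$ values in $\{0,1,2\}$ are compatible. Define $b$ in the same way for $B_1$, its lower neighbors and the values $\{0,-1\}$.

A loss has three possibilities on $(E_0,E_1)$, only one of which allows $h(B_1)=-2$. So the number of losses is at most
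\[ \frac{3a}{2}\Big(3b+\frac b2\Big)\le 6ab. \]
Now set $h(E_0)=h(E_1)=0$. Choose the values on $(N_0,N_1)$ from $\{(0,0),(0,1),(1,0)\}$, the value at $V_1$ from $\{0,1\}$, and one of the $a$ and $b$ values at $A_1$ and $B_1$. By parts (i) and (iii) of Claim~\ref{cl:moves}, this gives $6ab$ gains.

If $\phi$ is the maximum, a loss has $E_0,E_1$ negative and at least one of $N_0,N_1$ positive. A gain has $N_0,N_1$ zero and $E_0,E_1$ not both negative. This is the previous situation reflected in line $k$ and negated. The same count applies, with part (ii) of Claim~\ref{cl:moves} in place of part (iii).
\end{proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Condition on the frame, and switch the runs from the old rule to the new rule one after another. At each switch, the number of functions whose intermediate configuration has a crossing changes by the sum of $|\cG|-|\cL|$ over all non-constant $\phi$. This sum is non-negative by Lemmas~\ref{lem:one} and~\ref{lem:two}. Claim~\ref{cl:ends} completes the proof.
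\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crossing}]
Every crossing contains one which stays between the lines $\pm2s$. Hence $\cH^+$ is the event that $\omega_{2s}$ has a crossing. By Proposition~\ref{prop:step}, it suffices to show that a crossing of $\omega_{-2s+2}$ excludes $\cH^-$.

Under the new rule, a blocked vertex has at most one open edge. Indeed, a negative vertex has none. Any other blocked vertex has both upper edges closed and has a negative lower neighbor. So a self-avoiding crossing of $\omega_{-2s+2}$ contains a path of unblocked vertices in $\{|p|\le s\}$ from line $2s-1$ to line $-2s+3$.

Now take a self-avoiding path realizing $\cH^-$. If an interior vertex of it is not negative, then its two neighbors on the path are negative. They are either opposite, in which case the vertex is blocked, or diagonal to each other, in which case we skip the vertex. This gives a $*$-path of blocked vertices in $\{|\ell|\le s\}$ from $\{p\ge2s-1\}$ to $\{p\le-2s+1\}$. By planarity it must share a vertex with the unblocked path, which is impossible.
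\end{proof}

\section{Delocalization}\label{sec:deloc}

In this section we deduce the variance bounds. We confine the surface by a quadratic potential of strength $t$. Theorem~\ref{thm:crossing} shows that the confinement can be detected in every box of side about $t^{-1/2}$, so it costs entropy of order $t$ per vertex. Integrating this over the scales produces the logarithm.

\subsection{Definitions}
Let $b\in\{1/2,1\}$. The dual edge crossing an edge $xy$ is \emph{$b$-high} if $h(x)+h(y)\ge 2b-1$. Fix an integer $n\ge4$. A dual path is \emph{long} if its $\ell^\infty$ diameter is at least $3n$ and it crosses only edges of $\Lambda_{10n}$. Define the increasing events
\begin{align*}
\cP_b&:=\{\text{there is a long $b$-high dual path}\},\\
\cC_b&:=\{\text{some $b$-high dual circuit in $[-6n,6n]^2$ surrounds $\Lambda_n$}\},
\end{align*}
and let $\bar h_n$ be the average of $h$ over $\Lambda_n$. The four dual edges around a vertex with $h\ge1$ are $1$-high. It follows that
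\begin{equation}\label{eq:star}
\text{a $*$-path in $\{h\ge1\}\cap\Lambda_{10n-1}$ of diameter at least $3n$ implies $\cP_1$, and hence $\cP_{1/2}$.}
\end{equation}

A law on Lipschitz functions on $\Lambda_{10n}$ is \emph{uniform inside} if, given the values on $\partial\Lambda_{10n}$, it is uniform over their Lipschitz extensions.

For $0<t\le1$ and $a\in\R$, define a probability measure on all Lipschitz functions on $T_L$ by
\[ \mu_{t,a}(h):=\frac1{Z(t,a)}\exp\Big(-\frac t2\sum_{x\in T_L}(h(x)-a)^2\Big). \]
It is positively associated, stochastically increasing in $a$, and invariant under the symmetries of the torus. Under this measure, let
\[ m(a):=\E[h(0)],\qquad\chi(a):=\sum_{x\in T_L}\Cov(h(0),h(x)). \]
Then $m'=t\chi$, while $m(0)=0$ and $m(1/2)=1/2$ by symmetry. Call $a\in[0,1/2]$ \emph{good} if $\chi(a)\le2/t$. By Markov's inequality, the good values have Lebesgue measure at least $1/4$.

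\subsection{Main lemmas}

\begin{lemma}\label{lem:long}
If the law of $h$ is uniform inside, then with probability at least $1/2$, one of $h$ and $-h$ belongs to $\cP_{1/2}$.
\end{lemma}
\begin{proof}
Let $K$ be the union of the components of $\{h\ne0\}$ which meet $\partial\Lambda_{10n}$. Let $U$ consist of $K$, its neighbors, and $\Z^2\setminus\Lambda_{10n-1}$. Condition on $U$ and on the values of $h$ in $U\cap\Lambda_{10n}$. If $U$ meets $\Lambda_{6n}$, then \eqref{eq:star} applies to $h$ or to $-h$.

Suppose that it does not. The set $U$ is connected, and $h$ vanishes at every vertex of $U$ adjacent to its complement. On that complement, $h$ is therefore uniform with zero boundary values. By Theorem~\ref{thm:crossing} with $s=3n$, one of $\cH^\pm$ fails with conditional probability at least $1/2$.

Suppose that $\cH^+$ fails, the other case being symmetric. By planar duality, there is a dual path from $\{p=-s\}$ to $\{p=s\}$ which crosses only edges of $\{|p|\le s,\ |\ell|\le2s\}$ having no endpoint with $h\equiv1\pmod4$. This path is long. The endpoints of the crossed edges form a connected set on which $h\ne1$. On this set, either $h\ge2$ throughout or $h\le0$ throughout. So $h$ or $-h$ belongs to $\cP_{1/2}$.
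\end{proof}

The next lemma uses the standard cluster reflection; see \cite{Sheffield,CAP}.

\begin{lemma}\label{lem:reflect}
If the law of $h$ is uniform inside, then $\Pr(\bar h_n\ge b)\ge\frac12\Pr(\cC_b)$.
\end{lemma}
\begin{proof}
Consider the graph on $\Lambda_{10n}$ formed by the edges $xy$ with $|h(x)-b|+|h(y)-b|>1$. The endpoints of such an edge lie strictly on the same side of $b$. Let $h'$ equal $2b-h$ on the components which avoid $\partial\Lambda_{10n}$, and equal $h$ elsewhere. Then $h'$ is Lipschitz and defines the same graph. So $h\mapsto h'$ is an involution fixing the boundary values, and it preserves the law.

Suppose that $\cC_b$ occurs, and let $x\in\Lambda_n$. If $h(x)<b$, then no edge in the component of $x$ is crossed by a $b$-high dual edge. The component thus lies inside the circuit, and $h(x)+h'(x)=2b$. If $h(x)\ge b$, then $h(x)+h'(x)\ge2b$ whether or not $x$ is reflected. Hence one of $h,h'$ has average at least $b$ on $\Lambda_n$.
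\end{proof}

\begin{lemma}\label{lem:tv}
There are absolute constants $\delta>0$ and $K_0\ge4$ with the following property. Let $a$ be good, $n\ge K_0t^{-1/2}$ and $L\ge21n$. Then the total variation distance between the marginal of $\mu_{t,a}$ on $\Lambda_{10n}$ and any law which is uniform inside is at least $\delta$.
\end{lemma}
\begin{proof}
Let $\nu$ be uniform inside, at distance $\epsilon\le1/4$ from the marginal of $\mu:=\mu_{t,a}$. We first arrange that, for some $b\in\{1/2,1\}$,
\begin{equation}\label{eq:setup}
m(a)\le b-\tfrac14\qquad\text{and}\qquad\mu(\cP_b)\ge\tfrac18.
\end{equation}

If $m(a)\le1/4$, take $b=1/2$. By Lemma~\ref{lem:long}, one of $\pm h$ belongs to $\cP_{1/2}$ with $\mu$-probability at least $1/4$. Since $a\ge0$, $h$ stochastically dominates $-h$, and \eqref{eq:setup} follows.

If $m(a)>1/4$, apply the map $h\mapsto1-h$ to both $\mu$ and $\nu$. This replaces $a$ by $1-a\ge1/2$, preserves $\chi$ and $\epsilon$, and makes the mean less than $3/4$. Take $b=1$. The box $\Lambda_{2n}$ has a left-right $*$-crossing in $\{h\ge1\}$ or a top-bottom $*$-crossing in $\{h\le0\}$, and these are equally likely under $\mu_{t,1/2}$. So $\mu(\cP_1)\ge1/2$, by \eqref{eq:star} and monotonicity in $a$.

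Extend $h$ periodically to $\Z^2$. The $b$-high edges form a positively associated percolation on the dual lattice, invariant under its symmetries. A long path crosses, in the short direction, one of at most $50$ fixed dual rectangles of dimensions $2n\times22n$. By \eqref{eq:setup} and Theorem~\ref{thm:RSW}, such a rectangle is crossed in the long direction with probability at least $c$. Combining four such crossings by positive association gives $\mu(\cC_b)\ge c_1$ for an absolute constant $c_1>0$.

On the other hand, all covariances are non-negative, so $\Var_\mu(\bar h_n)\le\chi(a)/|\Lambda_n|\le1/(2K_0^2)$. Chebyshev's inequality, \eqref{eq:setup} and Lemma~\ref{lem:reflect} now give
\[ \frac8{K_0^2}\ge\mu(\bar h_n\ge b)\ge\nu(\bar h_n\ge b)-\epsilon\ge\frac{c_1-\epsilon}2-\epsilon. \]
For $K_0$ large, this forces $\epsilon\ge c_1/6$.
\end{proof}

\begin{prop}\label{prop:small}
There is an absolute constant $\kappa>0$ such that for all large $L$, a uniform Lipschitz function $h$ on $Q_L$ with zero boundary values satisfies
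\[ \Pr\big(\|h\|_2^2\le\kappa L^2\log L\big)\le e^{-L^{3/2}}. \]
\end{prop}
\begin{proof}
Write $M_L:=|\Lip(T_L,0)|$, and let $H$ denote entropy. Let $1/L\le t\le1$ and $a\in[0,1/2]$.

Under $\mu_{t,a}$, given the increments of $h$, the average of $h-a$ takes values $z$ in a translate of $\Z$ with weights $e^{-tL^2z^2/2}$. Each value of $h$ is within $L$ of the average of $h$. Hence $\E[h(x)^2]\le CL^2$, and so $H(h(x))\le C\log L$. Any law $\mu'$ on Lipschitz functions on $T_L$ which has the same marginal as $\mu_{t,a}$ at some vertex therefore satisfies
\begin{equation}\label{eq:entropy-max}
H(\mu')\le\log M_L+C\log L.
\end{equation}

Suppose that $a$ is good, and set $n:=\lceil K_0t^{-1/2}\rceil$. Place $J\ge ctL^2$ disjoint translates of $\Lambda_{10n}$ in $T_L$, and let $W$ be the complement of their interiors. Let $\mu'$ be obtained from $\mu_{t,a}$ by resampling the interiors uniformly. Denote by $h_j$ and $\tau_j$ the interior and boundary values in the $j$th box, and by $Z^{\tau_j}$ the number of Lipschitz extensions of $\tau_j$. Then
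\[ H(\mu_{t,a})\le H(h|_W)+\sum_j H(h_j\mid\tau_j),\qquad H(\mu')=H(h|_W)+\sum_j\E[\log Z^{\tau_j}]. \]
The difference $\E[\log Z^{\tau_j}]-H(h_j\mid\tau_j)$ is the relative entropy of the marginal of $\mu_{t,a}$ on the $j$th box with respect to that of $\mu'$. It is at least $2\delta^2$, by Lemma~\ref{lem:tv} and Pinsker's inequality. With \eqref{eq:entropy-max}, this gives
\begin{equation}\label{eq:deficit}
H(\mu_{t,a})\le\log M_L-ctL^2+C\log L\qquad\text{for good }a.
\end{equation}

Define
\[ g(t):=2\int_0^{1/2}\log\frac{M_L}{Z(t,a)}\,da. \]
We have $H(\mu_{t,a})=\log Z-t\,\partial_t\log Z$. Using \eqref{eq:deficit} for good $a$ and \eqref{eq:entropy-max} for the other values, we obtain for large $L$ that
\[ -t^2\Big(\frac{g(t)}t\Big)'=g(t)-tg'(t)\ge ctL^2,\qquad 1/L\le t\le1. \]
Summing over the additive constant shows that $Z(1,a)\le CM_L$, so $g(1)\ge-C$. Integrating from $t_0:=L^{-1/2}$ to $1$ yields $g(t_0)\ge c_2L^{3/2}\log L$ for an absolute constant $c_2>0$. Thus, for some $a\in[0,1/2]$,
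\[ Z(t_0,a)\le M_L\exp(-c_2L^{3/2}\log L). \]

Put $\kappa:=c_2/2$. A function on $Q_L$ with zero boundary values defines a function on $T_L$. If $\|h\|_2^2\le\kappa L^2\log L$, it contributes at least $\exp(-L^{3/2}(\kappa\log L+1))$ to $Z(t_0,a)$. For large $L$ there are therefore at most $M_Le^{-2L^{3/2}}$ such functions. Finally, choosing first the values on the two axes of the torus and applying Lemma~\ref{lem:center} gives $M_L\le3^{2L}Z_L^0$.
\end{proof}

\subsection{Proof of theorems}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
We may assume that $r:=\lfloor\|x\|^{1/2}\rfloor$ is large. Note that $L\ge2r^2$. Place $J:=\lfloor L/r\rfloor^2$ translates of $Q_r$ along a grid through $0$, with disjoint interiors. The complement $W$ of these interiors is connected and has at most $2rL+2rJ\le6rJ$ vertices.

Let $\tau$ denote the boundary values of $h$ on a translate of $Q_r$. Up to an additive constant, their law does not depend on the translate. Hence
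\[ J\log Z_r^0\le\log|\Lip(T_L,0)|=H(h|_W)+J\,\E[\log Z_r^\tau]\le7rJ+J\,\E[\log Z_r^\tau]. \]
Since $Z_r^\tau\le Z_r^0$, Markov's inequality shows that $Z_r^\tau\ge e^{-14r}Z_r^0$ with probability at least $1/2$.

Fix such a $\tau$, and let $\sigma^2$ be the sum of the conditional variances of $h$ over the box. At least half of the extensions of $\tau$ lie within Euclidean distance $\sqrt2\sigma$ of the conditional mean. Their number exceeds $e^{-r^{3/2}}Z_r^0$. By Lemma~\ref{lem:center} and Proposition~\ref{prop:small},
\[ (\sqrt2\sigma+r/2)^2>\kappa r^2\log r, \]
so $\sigma^2\ge cr^2\log r$.

Consequently, at some interior position of $Q_r$ the expected conditional variance is at least $c\log r$. Choose the translate of $Q_r$ in which $x$ occupies this position. It does not contain $0$, and
\[ \Var(h(x))\ge\E\big[\Var(h(x)\mid\tau)\big]\ge c\log r. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:box}]
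For a box $Q$ containing $0$, let $h_Q$ be the uniform Lipschitz function on $Q$ with zero boundary values. We may assume that $L$ is large. By Proposition~\ref{prop:small}, some translate $Q\subset\Lambda_L$ of $Q_L$ satisfies $\E[h_Q(0)^2]\ge c\log L$. It remains to compare $Q$ with $\Lambda_L$.

Let $f$ be a uniform homomorphism on $\Lambda_L\times\{0,1\}$ which vanishes at the even vertices of $\partial\Lambda_L\times\{0,1\}$. Identifying these vertices puts us in the setting of Theorem~\ref{thm:BHM}. Let $\mathcal D$ be the event that $f$ vanishes at all even vertices $(x,i)$ with $x$ outside the interior of $Q$. This event is decreasing in $|f|$, so
\[ \E[f(0,0)^2]\ge\E[f(0,0)^2\mid\mathcal D]. \]

Define $u$ by \eqref{eq:yadin}. It has boundary values in $\{0,1\}$ on $\partial\Lambda_L$, and it is uniform given these values. So $u(0)$ lies stochastically between $h_{\Lambda_L}(0)$ and $h_{\Lambda_L}(0)+1$. Hence $f(0,0)$ can be coupled to be within $1$ of $h_{\Lambda_L}(0)$. Conditioned on $\mathcal D$, the same holds with $Q$ in place of $\Lambda_L$. Therefore
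\[ \E[h_{\Lambda_L}(0)^2]^{1/2}\ge\E[h_Q(0)^2]^{1/2}-2. \]
As $h_{\Lambda_L}(0)$ has mean zero, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hom}]
With $u$ as in \eqref{eq:yadin}, the function $h:=u-u(0)$ is uniform in $\Lip(T_L,0)$, and $|f(x,0)-h(x)|\le1$. Apply Theorem~\ref{thm:torus}.
\end{proof}

\section{Discussion and Open Problems}

\subsection{The weighted model}
Give weight $w\in(0,1]$ to each edge along which the height changes. For small $w$ the surface is localized, by a Peierls argument, and we have shown that it is delocalized for $w=1$. Is it delocalized for all $w$ close to $1$? The proof of Lemma~\ref{lem:one} does not answer this. When $w<1$, flattening a face in which $N_0$ has a positive neighbor creates a new step, whose cost must be recovered elsewhere.

\subsection{More layers}
Let $d_c$ be the least $d$ for which homomorphisms on $\Z^2\times\{0,1\}^d$ are localized. It is finite by \cite{Peled}, and Corollary~\ref{cor:hom} together with \cite{CPST} shows that $d_c\ge2$. It would be interesting to determine $d_c$, and to decide whether localization holds for every $d\ge d_c$.

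\end{document}
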